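# Oblivious Transfer Extension with Sublinear Communication from a Random Oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties who share a few oblivious transfers (OTs) and a random oracle wish to generate many random OTs while communicating as little as possible. With work $2^{O(\tau)}$ per OT and $\lambda$ bits of security, the best known protocol, SoftSpokenOT, sends about $\lambda/\tau$ bits per OT. Known protocols with sublinear communication rely on structured assumptions such as learning parity with noise. We show that the factor $\tau$ can be replaced by $K=\tau^{(1+o(1))\log\tau/\log\log\tau}$, and that $1/K$ bits per OT suffice whenever $\lambda\le K$. In particular, a random oracle alone yields polynomial-time OT extension with $o(1)$ bits per OT and superpolynomial security. At exponential security, the known cost $\lambda/\log\lambda$ drops by more than any power of $\log\lambda$. Security holds against malicious parties who are limited only in their number of oracle queries. The construction combines a Frankl–Wilson identity in characteristic two with low-degree polynomials in characteristic three. We also discuss chosen-input OT and two-party computation.

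## I. Introduction

Oblivious transfer is the basic resource of secure computation. A sender holds two strings, and a receiver learns one of them without revealing which. Every two-party functionality can be computed securely from OT [1], [2], but OT cannot be built from a random oracle [3]. Beaver [4] showed that a few *base* OTs can nevertheless be extended to many by symmetric cryptography. Ishai, Kilian, Nissim and Petrank [5] gave an efficient extension protocol in the random oracle model.

As an application, consider evaluating a Boolean circuit between semi-honest parties. Each AND gate consumes two random OTs and four bits of communication [6], [7]. Generating one random OT by [5] costs $\lambda$ bits, where $\lambda$ is the security level. Almost all the traffic is therefore spent on correlated randomness that is independent of the inputs.

We consider parties who have a random oracle and a number of base OTs that does not grow with the number $M$ of outputs. Our goal is to minimize the communication per output. Two questions are, to our knowledge, open in this model. Can polynomial-time parties use $o(M)$ bits in total, or even $O(M)$, and be secure against all polynomial-time attacks? Is a cost of order $\lambda/\log\lambda$ per OT necessary for security $2^\lambda$?

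We answer the first question positively and the second negatively. Theorem IV.2 and Corollary IV.3 give the following amortized costs for random string OT. In the first row, $\kappa$ is the usual asymptotic security parameter.

| Work per OT | Security | Bits per OT in [8] | Bits per OT here |
|---|---|---|---|
| $\mathrm{poly}(\kappa)$ | $\kappa^{\omega(1)}$ | $\omega(1)$ | $o(1)$ |
| $\mathrm{poly}(\lambda)$ | $2^\lambda$ | $\Theta(\lambda/\log\lambda)$ | $\lambda/(\log\lambda)^{\omega(1)}$ |
| $2^{\lambda^{o(1)}}$ | $2^\lambda$ | $\lambda^{1-o(1)}$ | $1/\lambda$ |

The closest earlier work is Roy's SoftSpokenOT [8]. It obtains, without communication, additive shares of the product of a pseudorandom bit held by the receiver and a $\tau$-bit secret held by the sender. It runs $\lambda/\tau$ such instances and spends about one bit on each to make the receiver's bits agree. With constant communication, its security is thus only polynomial in its work. Kolesnikov and Kumaresan [9] save a logarithmic factor over [5] when the transferred strings are short. Even the product of these two savings is $O(\log^2\lambda)$ at polynomial work. Ishai, Krawczyk and Rabin [10] recently rederived Roy's small-domain generator by secret replication and extended it to multiparty correlations.

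Sublinear communication is known under stronger assumptions. The silent OT extension of Boyle et al. [11] uses learning parity with noise, and other constructions use number-theoretic assumptions [12], [13]. The lower bounds of [14] and [15] concern the number of rounds and the sender's communication for chosen messages, respectively. They do not restrict the cost of random OT.

We retain Roy's generator but change what the receiver's message accomplishes. Instead of forcing the receiver's bits to agree, it forces them into a binary code of rate close to one. Each information bit of this code is the sum of the bits in any one of many repair sets. We correlate the sender's short secrets so that all positions in a repair set know a common symbol, while different repair sets of the same bit have independent symbols. Local summation then multiplies each information bit by a long secret.

A dimension count shows that secrets linear over $\mathbb F_2$ cannot gain anything in this way. Ours are linear over $\mathbb F_3$. The set system we use is due to Frankl and Wilson [16]. Playing two characteristics against each other on such systems is an idea of Alon [17], which Lubetzky and Stav [18] applied to index coding. Mixed moduli also underlie matching-vector codes [19].

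Our results are asymptotic. The codes are far too long for practice, and we do not claim that the new tradeoff is optimal.

Section II gives the model and reduces OT extension to a coding problem. Section III presents the algebraic tools, and Section IV uses them to construct the codes. Section V gives a numerical example, and Section VI discusses extensions. The deferred proofs are in Section VII.

*Notation and some preliminaries.* Logarithms are to base 2, and $[n]=\{1,\dots,n\}$. For $e\in\mathbb F_2^I$ and $J\subseteq I$, the restriction of $e$ to $J$ is $e_J$. We use one standard result [1], [2]. A randomized two-party functionality with a circuit of size $S$ can be realized from ideal OTs against a malicious party, with abort, a straight-line simulator and statistical error $2^{-\lambda}$. The time, communication and number of OTs are $\mathrm{poly}(S,\lambda)$.

## II. Communication cost for code-based extension

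The parties have a private channel, ideal base OTs and a random oracle. They wish to realize $M$ independent *random OTs*. In each, the sender obtains uniform strings $z_0,z_1\in\{0,1\}^\lambda$, and the receiver obtains a uniform bit $\beta$ and the string $z_\beta$. As usual [20], a corrupted party may abort or choose its own outputs. The honest party's outputs are then uniform subject to consistency.

The adversary corrupts at most one party at the outset and may deviate arbitrarily. It is computationally unbounded and is shown the honest outputs at the end. It makes at most $Q$ classical oracle queries, counting those made after it sees the outputs. A protocol has *error* $\delta(Q)$ if a simulator with access to the ideal functionality reproduces the adversary's view, including the honest outputs, within statistical distance $\delta(Q)$. Our simulators are efficient, and they neither rewind the adversary nor program the oracle.

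Our protocols are specified by the following object.

**Definition II.1 (Labelled code).** A *labelled code* consists of:

- a binary linear code $\mathcal C\subseteq\mathbb F_2^I$ with an information set $J\subseteq I$;
- a random secret $Z$, which determines a *label* $s_a(Z)\in[L]$ for each $a\in I$ and a nonzero vector $\Delta_j(Z)\in\mathbb F_2^w$ for each $j\in J$;
- public functions $f_{j,a}:[L]\to\mathbb F_2^w$.

We require, for every $e\in\mathcal C$, every $j\in J$ and every value of $Z$, that
$$\sum_{a\in I}e_a\,f_{j,a}(s_a(Z))=e_j\,\Delta_j(Z).\tag{1}$$
The code has *strength* $\lambda$ if $\Pr[\Delta_j(Z)=d]\le2^{-\lambda}$ for all $j$ and $d$. With $N=|I|$, $m=|J|$ and $r=N-m$, its *overhead* is $r/m$. It is *explicit* if, in time $\mathrm{poly}(N,L,w)$, all these objects can be computed and $Z$ can be sampled within statistical distance $2^{-\lambda}$.

Fix a linear syndrome map $\sigma:\mathbb F_2^I\to\mathbb F_2^r$ with kernel $\mathcal C$. Since $J$ is an information set, $e\mapsto(\sigma(e),e_J)$ is a bijection.

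A *table* is an array $u\in\mathbb F_2^{I\times[L]}$. Define the linear maps
$$e_a(u)=\sum_s u_{a,s},\qquad \sigma(u)=\sigma(e(u)),\qquad F_j(u)=\sum_{a,s}u_{a,s}f_{j,a}(s).$$
Call the cells $(a,s_a(Z))$ *hidden* and the others *visible*. Write $u\equiv v$ if $u$ and $v$ agree on the visible cells.

Suppose that $u\equiv v$ and $\sigma(u)=\sigma(v)$. Then $u+v$ is zero on the visible cells, and its hidden cells form the codeword $e(u+v)$. Hence (1) gives
$$F_j(u)+F_j(v)=\big(e_j(u)+e_j(v)\big)\Delta_j(Z).\tag{2}$$

We can now describe the protocol. Split the oracle into independent functions $G$ and $C$, with one-bit outputs, and $H$, with $\lambda$-bit outputs. Put $R=\lceil M/m\rceil$ and $R'=r+\lambda$.

1. *Setup.* Using the base OTs, the parties securely sample $Z$ and independent uniform seeds $\gamma_{a,s}\in\{0,1\}^\lambda$. The receiver gets all the seeds. The sender gets $Z$ and the seeds of the visible cells.

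2. *Syndromes.* For each $\rho\in[R+R']$, the receiver forms the table $u^\rho_{a,s}=G(a,s,\gamma_{a,s},\rho)$ and sends $c^\rho=\sigma(u^\rho)$.

3. *Challenge.* The sender sends a uniform $\nu\in\{0,1\}^\lambda$. Let $\chi_{i\rho}=C(\nu,i,\rho)$. For any sequence $(x^\rho)$ of vectors and any $i\in[R']$, write
$$\bar x^i=x^{R+i}+\sum_{\rho\le R}\chi_{i\rho}\,x^\rho .$$

4. *Check.* The receiver sends the tables $\tilde u^i=\bar u^i$. The sender, who can compute all visible cells, aborts unless $\tilde u^i\equiv\bar u^i$ and $\sigma(\tilde u^i)=\bar c^i$ for every $i$.

5. *Output.* For each $\rho\le R$, the sender fills in the hidden cells to obtain the unique $v^\rho\equiv u^\rho$ with $\sigma(v^\rho)=c^\rho$ and $e_J(v^\rho)=0$. In the OT indexed by $(j,\rho)\in J\times[R]$, it outputs
$$z_\beta=H\big(j,\rho,F_j(v^\rho)+\beta\Delta_j(Z)\big),\qquad\beta\in\{0,1\}.$$
The receiver outputs $e_j(u^\rho)$ and $H(j,\rho,F_j(u^\rho))$.

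Correctness follows from (2). The rows with one hidden cell come from [8], and the final hashing comes from [5]. Steps 3 and 4 are a random linear check of the kind used in [21], [8].

**Theorem II.2.** *For an explicit labelled code of strength $\lambda$, the protocol generates $M$ random OTs with error at most $3(Q+1)2^{-\lambda}$. It uses at most $W$ base OTs, time $MW\,\mathrm{polylog}\,M$, and*
$$\frac rm\,M+W$$
*bits of communication, where $W=\mathrm{poly}(N,L,w)$ does not depend on $M$.*

The proof is given in Section VII-A. We thus seek codes of small overhead with $N,L\le2^{O(\tau)}$.

**Example II.3.** Take the repetition code of length $\lceil\lambda/\tau\rceil$ with independent uniform $\tau$-bit labels. Let $\Delta$ be the concatenation of the labels, followed by a 1. The overhead is $\lceil\lambda/\tau\rceil-1$, and the protocol is essentially SoftSpokenOT.

Using a better code does not help as long as everything is linear over $\mathbb F_2$.

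**Lemma II.4.** *Suppose that $Z$ ranges over a binary vector space, the labels are linear maps into $\mathbb F_2^\tau$, and the $f_{j,a}$ are affine. Then strength $\lambda$ requires overhead at least $\lambda/\tau-1$.*

*Proof.* Let $g_a\in\mathbb F_2^J$ be the vector with $e_a=g_a^{\mathsf T}e_J$ for all $e\in\mathcal C$. The $g_j$ with $j\in J$ are the unit vectors. By (1), each $\Delta_j$ is affine. Replace $\Delta_j$ and $f_{j,a}$ by their linear parts, which still satisfy (1). For every linear functional $\theta$ on $\mathbb F_2^w$,
$$\theta(\Delta_j(Z))\,g_j=\sum_a\theta\big(f_{j,a}(s_a(Z))\big)\,g_a .$$
View both sides as linear maps of $Z$. The $a$th summand lies in a space of dimension at most $\tau$ that does not depend on $j$ or $\theta$. The left sides span a space of dimension $\sum_j\operatorname{rank}\Delta_j\ge m\lambda$. Therefore $N\tau\ge m\lambda$. ∎

The next section supplies the tools for avoiding this bound.

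## III. An identity in two characteristics

Let $q\ge4$ be a power of 4, and let $t=6q$. Let $\mathcal X$ and $\mathcal B$ be the families of subsets of $[t]$ of sizes $2q-1$ and $q-1$, respectively. We identify a subset with its indicator column vector in $\mathbb F_3^t$. For $x,y\in\mathcal X$, write $x\sim y$ if $|x\cap y|=q-1$. The following is a form of the Frankl–Wilson argument [16].

**Lemma III.1.**

*(a) For every $v\in\mathbb F_2^{\mathcal X}$ and $x\in\mathcal X$,*
$$\sum_{b\in\mathcal B:\,b\subset x}\ \sum_{y\in\mathcal X:\,y\supset b}v_y=v_x+\sum_{y\sim x}v_y .$$

*(b) In $\mathbb F_3$, we have $x^{\mathsf T}x=1$ for $x\in\mathcal X$, and $y^{\mathsf T}x=0$ whenever $y\sim x$.*

*(c) $|\mathcal B|/|\mathcal X|\le2^{-q}$.*

*Proof.* The coefficient of $v_y$ on the left of (a) is $\binom{|x\cap y|}{q-1}$. By Lucas' theorem, it is odd exactly when $|x\cap y|\equiv q-1\pmod q$. The intersection size is then $q-1$ or $2q-1$, that is, $y\sim x$ or $y=x$.

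Since $q\equiv1\pmod3$, we have $2q-1\equiv1$ and $q-1\equiv0\pmod 3$. This proves (b).

For (c), each of the $q$ ratios $\binom t{i+1}/\binom ti=(t-i)/(i+1)$ with $q-1\le i\le2q-2$ is at least 2. ∎

Thus a few binary parities recover any $v_x$ up to interference from the neighbours of $x$, and those neighbours are orthogonal to $x$ over $\mathbb F_3$.

We also need a secret that has little entropy on a $t$-dimensional subspace and much entropy elsewhere. Fix integers $n,D,K$ with $1\le D\le\min\{n,t\}$ and $1\le K\le\binom nD$. Let $o_1,\dots,o_K\in\{0,1\}^n\subset\mathbb F_3^n$ be distinct vectors of weight $D$.

**Lemma III.2.** *Let $P$ be a uniformly random polynomial over $\mathbb F_3$ in $n$ variables, of total degree at most $D$.*

*(a) For each $A\in\mathbb F_3^{n\times t}$, there is a multilinear polynomial $P_A$ of degree at most $D$ with $P_A(x)=P(Ax)$ for all $x\in\{0,1\}^t$.*

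*(b) For each $p\in\mathbb F_3^n$, the values $P(p+o_1),\dots,P(p+o_K)$ are independent and uniform.*

*Proof.* For (a), expand $P(Ax)$ and replace each positive power of $x_i$ by $x_i$.

For (b), translation permutes the polynomials of degree at most $D$, so we may take $p=0$. The product of the variables in the support of $o_l$ equals 1 at $o_l$ and 0 at every other $o_{l'}$. Hence the linear map $P\mapsto(P(o_l))_l$ is onto $\mathbb F_3^K$. ∎

## IV. Codes with vanishing overhead

We construct the code in three steps.

1) *The code.* There is an information position $(A,y)$ for each $A\in\mathbb F_3^{n\times t}$ and $y\in\mathcal X$. There is a parity position $(B,l,b)$ for each $B\in\mathbb F_3^{n\times t}$, $l\in[K]$ and $b\in\mathcal B$. The codewords are defined by
$$e_{(B,l,b)}=\sum_{y\in\mathcal X:\,y\supset b}e_{(B-o_ly^{\mathsf T},\,y)} .\tag{3}$$
The sum is in $\mathbb F_2$, while the matrices in the subscripts are computed in $\mathbb F_3$.

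2) *The labels.* The secret $Z$ is the polynomial $P$ of Lemma III.2. A position of either kind whose first component is the matrix $A$ has label $P_A$. We identify $[L]$ with the set of multilinear polynomials over $\mathbb F_3$ of degree at most $D$ in $t$ variables.

3) *The repair sets.* For $j=(A,x)$ and $l\in[K]$, put $B=A+o_lx^{\mathsf T}$ and
$$\Gamma_{j,l}=\{(B,l,b):b\in\mathcal B,\ b\subset x\}\ \cup\ \{(B-o_ly^{\mathsf T},y):y\sim x\}.$$
Fix a bijection $\phi:\mathbb F_3\to\mathbb F_2^2\setminus\{0\}$. For a label $s$, the vector $f_{j,a}(s)$ consists of $K$ blocks of two bits. Its $l$th block is $\phi(s(x))$ if $a\in\Gamma_{j,l}$, and zero otherwise. Finally, set
$$\Delta_j(P)=\big(\phi(P(Ax+o_l))\big)_{l\in[K]} .$$

**Theorem IV.1.** *This is an explicit labelled code of strength $K\log3$, with*
$$\frac rm=\frac{K|\mathcal B|}{|\mathcal X|}\le K2^{-q},\qquad m=3^{nt}|\mathcal X|,\qquad\log_3L=\sum_{i=0}^D\binom ti,\qquad w=2K.$$

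*Proof.* Fix $j=(A,x)$ and $l$, and let $B=A+o_lx^{\mathsf T}$. For a codeword $e$, apply Lemma III.1(a) to $v_y=e_{(B-o_ly^{\mathsf T},y)}$. Here $v_x=e_j$, and by (3) the inner sums are the parity bits $e_{(B,l,b)}$. We obtain
$$\sum_{a\in\Gamma_{j,l}}e_a=e_j.\tag{4}$$

Next, Lemma III.1(b) gives
$$Bx=Ax+o_l,\qquad(B-o_ly^{\mathsf T})x=Bx\quad\text{for all }y\sim x.$$
Hence the label of every position in $\Gamma_{j,l}$ takes the same value $P(Ax+o_l)$ at $x$. Together with (4), this shows that the $l$th block of the left side of (1) is $e_j\,\phi(P(Ax+o_l))$. This proves (1).

The vector $\Delta_j$ is nonzero by the choice of $\phi$. By Lemma III.2(b), it is uniform on a set of size $3^K$. The other parameters follow by counting and Lemma III.1(c). Finally, $P$ has at most $(n+1)^D\le3^{nt}$ coefficients, so the code is explicit. ∎

The label length grows like $\binom tD$, whereas the strength can be as large as $\binom nD$. The overhead vanishes already when $t$ is a constant multiple of $\log K$. Balancing these quantities gives our main result, proved in Section VII-B.

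**Theorem IV.2.** *There is an integer-valued function*
$$K(\tau)=\tau^{(1+o(1))\log\tau/\log\log\tau}$$
*with the following property. For all sufficiently large $\tau$ and all positive integers $\lambda$ and $M$, there is a protocol in the random oracle model that generates $M$ random OTs with error at most $3(Q+1)2^{-\lambda}$ against a malicious party. With $K=K(\tau)$ and $W=\mathrm{poly}(2^\tau,\lambda)$, it uses at most $W$ base OTs, time $MW\,\mathrm{polylog}\,M$, and $\eta M+W$ bits of communication, where*
$$\eta=\begin{cases}1/K,&\lambda\le K,\\ 2\lambda/K,&\lambda>K.\end{cases}$$

**Corollary IV.3.** *The following amortized costs are achievable with a random oracle.*

*(a) With $W=\mathrm{poly}(\kappa)$, there is a protocol that sends $(\log\kappa)^{-\omega(1)}=o(1)$ bits per OT. Its error is negligible in $\kappa$ against every adversary making polynomially many, or even $2^{\mathrm{polylog}\,\kappa}$, queries.*

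*(b) With $W=\mathrm{poly}(\lambda)$ and error $3(Q+1)2^{-\lambda}$, the number of bits per OT is*
$$\lambda\big/(\log\lambda)^{(1+o(1))\log\log\lambda/\log\log\log\lambda}.$$

*(c) With $W=2^{\lambda^{o(1)}}$ and the same error, $1/\lambda$ bits per OT suffice.*

*Proof.* For (a), take $\tau=\lceil\log\kappa\rceil$ and $\lambda=K(\tau)=(\log\kappa)^{\omega(1)}$. For (b), take $\tau=\lceil\log\lambda\rceil$. For (c), take $\tau=\lceil2^{\sqrt{\log\lambda\log\log\lambda}}\rceil$, for which $K(\tau)=\lambda^{2+o(1)}$. ∎

In (a), the total communication, including the setup, is $o(M)$ once $M$ exceeds a fixed polynomial in $\kappa$.

## V. A numerical example

Take $q=4$, $t=24$, $D=1$ and $n=K=100$. Then $|\mathcal B|=2024$ and $|\mathcal X|=346104=171\cdot2024$. The code has overhead $100/171<0.6$, strength above 158, and labels shorter than 40 bits. By Lemma II.4, an $\mathbb F_2$-linear scheme with this strength and label length has overhead above $2.9$.

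The separation therefore appears already at the smallest $q$. However, this code has length above $3^{2400}$. The main obstacle to a practical version is that the code uses every matrix $A$.

## VI. Extensions

### A. Chosen inputs and circuit evaluation

A random OT is converted to an OT of chosen one-bit messages with one bit from the receiver and two from the sender [22]. Corollary IV.3(a) thus gives maliciously secure bit OT at $3+o(1)$ bits per instance. The sender still transmits both masked messages, in agreement with [15].

Two random bit OTs also yield a multiplication triple without interaction [7]. Semi-honest parties can therefore evaluate a Boolean circuit with $4+o(1)$ bits per AND gate, apart from inputs, outputs and a fixed polynomial setup cost. This requires only base OTs and a random oracle.

### B. Interaction and remaining questions

For semi-honest parties, Steps 3 and 4 and the extra $R'$ tables can be omitted. The extension then consists of a single message from the receiver. This message still grows with $M$, so we do not obtain a pseudorandom correlation generator in the sense of [11].

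With $o(1)$ bits per OT, our security exceeds every quasi-polynomial function of $W$, but it falls short of $2^{W^\epsilon}$. We do not know whether the latter is attainable. By Theorem II.2, it would follow from explicit labelled codes of strength $\lambda$ and overhead $o(1)$ with $N,L,w=\mathrm{poly}(\lambda)$.

## VII. Proofs

### A. Proof of Theorem II.2

Note first that $\lambda\le w$. The setup makes no oracle calls and has a circuit of size $\mathrm{poly}(N,L,w)$. By the result quoted in Section I, we may treat it as ideal at a cost of $2\cdot2^{-\lambda}$ in the error, which includes the error in sampling $Z$.

The remaining steps send $(R+R')r+\lambda+R'NL$ bits. Since $R\le M/m+1$ and $R'$ does not depend on $M$, the resource bounds follow. We prove security in three cases.

*Case 1: The sender is corrupted.* Consider a hybrid experiment in which the receiver fills the hidden cells of all its tables with independent uniform bits. It agrees with the real experiment until the adversary queries $G$ on a hidden cell with the correct seed. In the hybrid, these seeds are independent of the adversary's view. The two experiments are therefore within distance $Q2^{-\lambda}$.

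In the hybrid, condition on $Z$, the visible seeds and the oracle. Each row of a table contains one hidden cell, so the vectors $e(u^\rho)$ are independent and uniform in $\mathbb F_2^I$. Hence the vectors $e_J(u^\rho)$ are uniform and independent of all the syndromes, and thus of the challenge.

The table $\bar u^i$ is determined by its visible cells, its syndrome $\bar c^i$, and
$$e_J(\bar u^i)=e_J(u^{R+i})+\sum_{\rho\le R}\chi_{i\rho}\,e_J(u^\rho).$$
The first term on the right is a one-time pad. It follows that the output bits $e_j(u^\rho)$, $\rho\le R$, are uniform and independent of the sender's entire view and of the oracle.

The simulator runs the setup and plays the hybrid receiver. It computes the pairs $(z_0,z_1)$ of Step 5, which are functions of the sender's view and the oracle, and submits them to the functionality. By (2), the hybrid receiver outputs $(\beta,z_\beta)$ with $\beta=e_j(u^\rho)$. The ideal and hybrid experiments thus have the same distribution.

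*Case 2: The receiver is corrupted.* Let $u^\rho$ denote the tables determined by the seeds. The messages $c^\rho$ and $\tilde u^i$ are now arbitrary. Define the errors
$$\varepsilon^\rho=c^\rho+\sigma(u^\rho)\in\mathbb F_2^r .$$
We show that a receiver who passes the check has supplied tables that explain all its errors. The argument has three steps.

*Step 1.* We claim that, except with probability $(Q+1)2^{-\lambda}$, every $\varepsilon^\rho$ with $\rho\le R$ lies in the span of $\bar\varepsilon^1,\dots,\bar\varepsilon^{R'}$.

The errors are fixed before $\nu$ is drawn. Except with probability $Q2^{-\lambda}$, the adversary has not queried $C(\nu,\cdot,\cdot)$ by then. In that case $\chi$ is uniform and independent of the errors.

If the claim fails, some linear functional $\theta$ on $\mathbb F_2^r$ vanishes on all the $\bar\varepsilon^i$ but not on some $\varepsilon^\rho$ with $\rho\le R$. For a fixed $\theta$ with the latter property, the $R'$ bits $\theta(\bar\varepsilon^i)$ are independent and uniform. A union bound over $\theta$ gives probability at most $2^{r-R'}=2^{-\lambda}$, which proves the claim.

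*Step 2.* The simulator runs the setup and plays the honest sender, aborting if the check fails. By Gaussian elimination it writes $\varepsilon^\rho=\sum_i\alpha_{\rho i}\bar\varepsilon^i$ for each $\rho\le R$, taking $\alpha=0$ if this is impossible. It sets
$$\hat u^\rho=u^\rho+\sum_i\alpha_{\rho i}\,(\tilde u^i+\bar u^i).\tag{5}$$
For the OT indexed by $(j,\rho)$, it submits the bit $\beta=e_j(\hat u^\rho)$ and the string $H(j,\rho,F_j(\hat u^\rho))$.

Suppose that the check passes and the claim of Step 1 holds. Then $\tilde u^i+\bar u^i$ vanishes on the visible cells and has syndrome $\bar c^i+\sigma(\bar u^i)=\bar\varepsilon^i$. Consequently,
$$\hat u^\rho\equiv u^\rho\equiv v^\rho,\qquad\sigma(\hat u^\rho)=\sigma(u^\rho)+\varepsilon^\rho=c^\rho=\sigma(v^\rho).$$
By (2), the real sender's $z_\beta$ is the submitted string. Its other output $z_{1-\beta}$ is the value of $H$ at
$$\big(j,\ \rho,\ F_j(\hat u^\rho)+\Delta_j(Z)\big).\tag{6}$$
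The points (6) are distinct. Since $\Delta_j\ne0$, they also differ from the points that define the submitted strings. So their values are independent uniform strings, as in the ideal experiment, unless the adversary queries one of them.

*Step 3.* It remains to bound the probability, in the ideal experiment, that the check passes and a point (6) is queried at any time.

Modify that experiment so that the simulator always accepts. This changes nothing in the executions where the check would have passed, so it can only increase the probability. The receiver's seeds, the challenge and the computation (5) do not involve $Z$. In the modified experiment, the adversary's view and the tables $\hat u^\rho$ are therefore jointly independent of $Z$.

A query $(j,\rho,d)$ equals (6) only if $\Delta_j(Z)=d+F_j(\hat u^\rho)$, which has probability at most $2^{-\lambda}$. Summing over the queries and adding the bound of Step 1, the error in this case is at most $(2Q+1)2^{-\lambda}$.

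*Case 3: Neither party is corrupted.* The adversary sees only the outputs. Replace all the tables by uniform ones, at a cost of $Q2^{-\lambda}$ as in Case 1. The receiver's bits are then uniform.

Given $Z$ and $e(u^\rho)$, the vector $F_j(u^\rho)$ is uniform on a coset of
$$V_j=\operatorname{span}\{f_{j,a}(s)+f_{j,a}(s'):a\in I,\ s,s'\in[L]\}.$$
Applying (1) to a codeword with $e_j=1$ shows that $V_j$ contains the difference of any two values of $\Delta_j$. Hence $|V_j|\ge2^\lambda$.

Now replace the sender's two outputs in each OT by independent uniform strings. This can be noticed only by querying $H(j,\rho,\cdot)$ at $F_j(u^\rho)$ or $F_j(u^\rho)+\Delta_j(Z)$. Each query does so with probability at most $2\cdot2^{-\lambda}$. The error in this case is at most $3Q2^{-\lambda}$.

Adding the setup error, we get at most $3(Q+1)2^{-\lambda}$ in every case. ∎

### B. Proof of Theorem IV.2

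*Step 1: A code of strength $K$.* Let $\tau$ be sufficiently large, and put
$$D=\left\lfloor\frac{\log\tau}{8+\log\log\tau}\right\rfloor .$$
Let $q$ be the least power of 4 that is at least $2D\log\tau$. Set
$$t=6q\le48D\log\tau,\qquad n=\lfloor\tau/t\rfloor,\qquad K=\binom nD .$$
Since $tD=o(\log^3\tau)$, we have $n/D\ge\tau/\log^3\tau$. Thus
$$\left(\frac{\tau}{\log^3\tau}\right)^D\le K\le\tau^D,$$
which gives $\log K=(1+o(1))\log^2\tau/\log\log\tau$.

Apply Theorem IV.1 with these parameters. The strength is at least $K$, and the overhead is at most $K2^{-q}\le K\tau^{-2D}\le1/K$. The standard bound on binomial sums gives
$$\log_3L\le(3t/D)^D\le(144\log\tau)^D\le2^{D(8+\log\log\tau)}\le\tau .$$
Also $N\le2m\le2\cdot3^\tau2^t$ and $w=2K$. Hence $N$, $L$ and $w$ are all $2^{O(\tau)}$. If $\lambda\le K$, Theorem II.2 completes the proof.

*Step 2: Higher strength.* Suppose that $\lambda>K$, and let $g=\lceil\lambda/K\rceil$. Take the code whose words are $g$ copies $(e,\dots,e)$ of a word $e\in\mathcal C$, with the information set in the first copy. Label the copies using independent polynomials $P_1,\dots,P_g$. The public functions of the $i$th copy write their values into the $i$th of $g$ blocks.

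Then (1) holds block by block, with
$$\Delta_j=(\Delta_j(P_1),\dots,\Delta_j(P_g)).$$
The strength is at least $gK\ge\lambda$. The parameters $N$ and $w$ grow by the factor $g\le\lambda$, and $L$ is unchanged. The overhead is at most
$$g\left(1+\frac1K\right)-1=(g-1)+\frac gK\le\frac{2\lambda}K .$$
Theorem II.2 again gives the required protocol. ∎
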